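\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\varphi}
\newcommand{\sld}{\tilde\varphi}
\newcommand{\route}{\mathsf{route}}
\newcommand{\merge}{\mathsf{merge}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\polylog}{polylog}

\title{Geometric Matching with Real Supplies and Demands\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We are given points with real supplies and geometric ranges with real demands, $n$ objects in all, and a point may serve the ranges that contain it. We show that a maximum many-to-many matching can be computed, exactly and deterministically, with $n^{1+o(1)}$ operations on dynamic range-emptiness structures and $n^{1+o(1)}$ additional steps of a real RAM. The bound does not depend on the supplies and demands.

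For disks of arbitrary radii in the plane the running time is $n^{1+o(1)}$. For congruent disks, Cabello, Cheng, Cheong and Knauer obtained $O(n^{7/3}\log^2 n)$, and $O(n^{4/3+\eps})$ when the supplies and demands are small integers. We also solve the Euclidean bottleneck problem in the plane, with real supplies and demands, in $n^{1+o(1)}$ time.
\end{abstract}

\section{Introduction}

Distributing a commodity from providers to consumers is one of the oldest uses of network flows. Geometric instances have two features that get in the way of the fastest flow algorithms. The graph is described by $O(n)$ numbers but may have $\Theta(n^2)$ edges, and the amounts are often real numbers, such as lengths or areas. We deal with both features at once.

\paragraph{Geometric matching problems.}
Let $P$ be a set of points and $R$ a set of ranges, with $n=|P|+|R|$. A point $p$ has a real supply $s_p>0$ and a range $r$ has a real demand $d_r>0$. The \emph{incidence graph} $I(P,R)$ has an arc $(p,r)$ whenever $p\in r$. A \emph{matching} puts nonnegative amounts on the arcs so that at most $s_p$ leaves each $p$ and at most $d_r$ enters each $r$. It is \emph{maximum} if the total amount is as large as possible, and \emph{satisfying} if that total is $\min\{\sum_p s_p,\sum_r d_r\}$.

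For unit supplies and demands, Efrat, Itai and Katz~\cite{EIK} combined augmenting paths with range searching, which takes roughly $n^{3/2}$ time for congruent disks. Cabello, Cheng, Cheong and Knauer~\cite{CCCK} cover $I(P,R)$ by complete bipartite graphs. If these have $\sigma$ vertices in total, they find a maximum matching in $O(n\sigma\log\sigma)$ time, and in $O(\sigma^{1+\eps})$ time for polynomially bounded integers. The second bound rests on the flow algorithm of Chen et al.~\cite{CKLPPS}. The recent randomized algorithm of Wice~\cite{Wice} turns $\sigma^\eps$ into a polylogarithm, but it too needs integers and an explicit graph, and the known bound on $\sigma$ for congruent disks is $O(n^{4/3}\log n)$. For real data on an arbitrary bipartite graph, Dadush, Orlin, Sidford and V\'egh~\cite{DOSV} need $n^{\omega+o(1)}$ time, where $\omega\ge2$ is the exponent of matrix multiplication.

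\paragraph{Arbitrary supplies and demands.}
A \emph{neighbor structure} for a directed graph stores a set $U$ of vertices, initially empty, under insertions and deletions. Given any vertex $v$, it returns an out-neighbor of $v$ in $U$ if there is one, and likewise an in-neighbor. For $I(P,R)$ this means finding a stored point in a query range, or a stored range that contains a query point. We write $\tau\ge1$ for the amortized time per operation.

\begin{theorem}\label{thm:main}
Suppose that $I(P,R)$ has a neighbor structure with time $\tau$. For arbitrary real supplies and demands, a maximum matching can be computed in $n^{1+o(1)}\tau$ time on the real RAM. The algorithm is deterministic if the neighbor structure is.
\end{theorem}

The theorem gives the following deterministic bounds, all for real supplies and demands. The dimension $d$ and the number $\eps>0$ are constants.
\begin{itemize}
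\item For disks of arbitrary radii in the plane, and for halfspaces in $\Reals^3$, the time is $n^{1+o(1)}$. The bound in~\cite{CCCK} is $O(n^{5/2}\polylog n)$, or $O(n^{7/3}\log^2n)$ for congruent disks.
\item For axis-parallel boxes in $\Reals^d$ the time is $n^{1+o(1)}$ instead of $O(n^2\log^{d+1}n)$.
\item For halfspaces in $\Reals^d$, $d\ge4$, the time is $O(n^{2-2/(\lfloor d/2\rfloor+1)+\eps})$. The exponent in~\cite{CCCK} is $3-2/(d+1)$, or $2-2/(d+1)+\eps$ for small integers.
\item Given a cover by complete bipartite graphs of size $\sigma\ge n$, the time is $\sigma^{1+o(1)}$ instead of $O(n\sigma\log\sigma)$. This includes explicit bipartite graphs, which are covered by their edges.
\end{itemize}
Except in the third item, these bounds match the input size up to a subpolynomial factor.

\paragraph{Bottleneck instances.}
Now let the consumers be a second point set $Q$. The \emph{bottleneck problem} asks for a satisfying matching between $P$ and $Q$ whose longest edge is as short as possible.

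\begin{theorem}\label{thm:bottleneck}
Suppose that subsets of $P$ and of $Q$ can be maintained under insertions, deletions, and nearest-neighbor queries from the other set, in amortized time $\tau$. Then the bottleneck problem with real supplies and demands can be solved in $n^{1+o(1)}\tau$ time.
\end{theorem}

In the Euclidean plane this is $n^{1+o(1)}$, compared with $O(n^{7/3}\log^3n)$ in~\cite{CCCK}. In particular, the $\Omega(n^{4/3-\eps})$ lower bound conjectured there for unit supplies and demands does not hold.

\paragraph{Our approach.}
The outer loop is scaling with contraction, following Orlin~\cite{Orlin93,Orlin13}. There can be a linear number of scales, so we cannot search the whole graph at each of them. Dadush et al.~\cite{DOSV} single out the resulting difficulty: one has to connect the few vertices that matter at the current scale.

We do this with a data structure, the \emph{router}, that only ever increases the flow on the arcs. Whatever the arcs do not yet carry goes through a sparse network of resistors. The voltages tell us where to add flow, and the added flow in turn supports resistors of higher capacity. An overloaded resistor is removed and its energy pays for the removal, an idea of Christiano et al.~\cite{CKMST}. The network is kept near equilibrium by the minimum-ratio cycles of~\cite{CKLPPS,CKLMP}.

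\paragraph{Roadmap.}
Section~\ref{sec:tools} lists the results we use. Section~\ref{sec:outer} proves Theorem~\ref{thm:main} with the router as a black box. Section~\ref{sec:router} builds the router from two components, which are given in Sections~\ref{sec:frames} and~\ref{sec:plans}. Section~\ref{sec:bottleneck} treats the bottleneck problem.

\section{Tools for explicit graphs}\label{sec:tools}

We assume that $n$ exceeds a suitable constant. Our real RAM has the four arithmetic operations and comparisons. We round only numbers of magnitude $n^{O(1)}$, which can be done by binary search.

The graphs in this section may have parallel edges. They have at most $n^2$ vertices, edges and updates, and their numerical data are integers of magnitude $n^{O(1)}$ after a common scaling. All algorithms are deterministic. We write $\gamma=\exp(O(\log^{1-c_0}n))$, with a constant $c_0>0$, for a common bound on their overheads, chosen to exceed every polylogarithm. We also set
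\[
J=\lceil\log\log n\rceil,\qquad K=\lceil n^{2/J}\rceil .
\]
Both $K$ and $\gamma^{O(J)}$ are $n^{o(1)}$.

Consider an undirected graph in which each edge $e$ has an orientation, a length $\ell_e>0$ and a \emph{gradient} $g_e$. For a closed walk $W$, let $\ell(W)$ be its length and $g(W)$ the sum of its gradients, negated on edges traversed backwards. Its \emph{ratio} is $g(W)/\ell(W)$.

\begin{theorem}[Chen et al.~{\cite[Section 3]{CKLMP}}]\label{thm:cycle}
Under edge insertions and deletions, in amortized time $\gamma$ per update, one can maintain a closed walk whose ratio is at most $1/\gamma$ times the minimum ratio of a cycle, whenever that minimum is negative. The walk consists of at most $\gamma$ edges and paths in an explicitly maintained forest. The edges of the forest are copies of edges of the graph, or join two copies of one vertex, and each edge has at most $\gamma$ copies.
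\end{theorem}

As in~\cite{CKLPPS,CKLMP}, we store the forest in link-cut trees~\cite{ST}. We can then evaluate $\ell(W)$ and $g(W)$, send $t$ units of flow along $W$, and read the flow on an edge. Sending $t$ units adds $t\ell_e$ to the \emph{traffic} of $e$ for each traversal of $e$, in either direction. Given a threshold $\theta$, we can \emph{report} an edge no later than when its traffic since its last report reaches $\theta$, and no earlier than when it reaches $\theta/2$. For this we inspect an edge whenever one of its copies is removed or has collected traffic $\theta/(2\gamma)$. Sending $t$ units then takes amortized time $\gamma^{O(1)}(1+t\ell(W)/\theta)$.

\begin{theorem}[Kyng, Meierhans and Probst Gutenberg~\cite{KMP}]\label{thm:sparsifier}
Let $G$ be an undirected graph with edge lengths and let $T$ be a set of vertices. Under insertions and deletions of edges of $G$ and of elements of $T$, in time $\gamma$ per update, one can explicitly maintain a graph $H$ with edge lengths, of size at most $\gamma(1+|T|)$, with $T\subseteq V(H)\subseteq V(G)$. Distances in $H$ are at least those in $G$, and between vertices of $T$ they are at most $\gamma$ times those in $G$. Initialization takes time $\gamma$ per vertex and edge.
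\end{theorem}

The result is stated in~\cite{KMP} for maximum degree three. For the general case, replace each vertex by a path of negligible length, and identify the vertices of this path in $H$.

\begin{theorem}\label{thm:static}
Each of the following takes $n^{o(1)}$ time per vertex and edge.
\begin{enumerate}
\item[(a)] Computing an acyclic maximum flow~\cite{BCK,ST}.
\item[(b)] Maintaining the strongly connected components under arc insertions~\cite{CKLMP}.
\item[(c)] Partitioning the vertices of an undirected graph into pieces so that at most a quarter of the edges join different pieces, and any split of a piece into two parts is crossed by at least $1/\gamma$ times the smaller volume of the parts. The volume of a set is the sum of its degrees in the whole graph~\cite{CGLNPS,LS}.
\item[(d)] Computing, for a radius $r$, a family of rooted subtrees of depth $r\polylog n$ so that every ball of radius $r$ lies in the vertex set of one of them and every vertex lies in $\polylog n$ of them~\cite{ABCP}.
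\end{enumerate}
\end{theorem}

\section{Matching with arbitrary supplies and demands}\label{sec:outer}

\subsection{Flows and groups}

We solve a slightly more general problem. Let $D$ be a simple directed graph on $n$ vertices. Two of them, $a$ and $z$, are special: their only arcs are the \emph{terminal arcs} $(a,v)$ and $(v,z)$, for all other vertices $v$. Each other vertex has a real \emph{balance} $b_v$. A \emph{flow} on $D$ is a nonnegative function $x$ on the arcs, and $\dv x(v)$ is the outflow minus the inflow at $v$. For a vector on the vertices, its value on a set is the sum of the entries. A flow is \emph{feasible} if $\dv x(v)=b_v$ for all $v\ne a,z$. We want to minimize the flow into $z$.

Fix a set $Z$ with $z\in Z$ and $a\notin Z$ such that no arc leaves $Z$ and some feasible flow vanishes on all arcs entering $Z$. For example, take the vertices reachable from $z$ in the residual graph of an optimal flow. The algorithm does not know $Z$. Let $\loss(x)$ be the total flow on the arcs entering $Z$. A feasible flow sends $b(Z)+\loss(x)$ into $z$, so it is optimal exactly when its loss is zero.

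\begin{theorem}\label{thm:flow}
If $D$ has a neighbor structure with time $\tau$, then a feasible flow of loss zero, positive on $n^{1+o(1)}$ arcs, can be computed in $n^{1+o(1)}\tau$ time.
\end{theorem}

We maintain a partition of the vertices into \emph{groups}, initially singletons. Each group will lie inside $Z$ or outside $Z$. The groups that contain neither $a$ nor $z$ are \emph{ordinary}, and an arc is \emph{external} if it joins two groups. From now on, $x$ is \emph{feasible for} a vector $c$ if $\dv x(Y)=c(Y)$ for all ordinary groups $Y$. Feasibility and loss depend only on the external arcs. We use two observations.
\begin{itemize}
\item[(O1)] If $x$ misses these equations by $\xi$ in total, then adding $\xi$ units on terminal arcs makes it feasible and increases the loss by at most $\xi$.
\item[(O2)] If $x$ is feasible for $c$ and its external arcs of positive flow form no cycle of groups, then each of them carries at most $\loss(x)+\sum_{Y\text{ ordinary}}|c(Y)|$.
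\end{itemize}
To see (O2), decompose $x$ into paths. A path with no end in an ordinary group leads from the group of $a$ to the group of $z$, so it enters $Z$.

The router maintains a flow $X$ on $D$ that starts at zero and never decreases. It has two operations.
\begin{itemize}
\item $\merge(Y,Y')$ unites two groups that lie on the same side of $Z$.
\item $\route(c)$ takes a nonzero vector $c$, supported on ordinary groups, with $\|c\|_1\le n^{16}$. There must exist a flow that is feasible for $c$ and has loss at most $n^{-3}$.
\end{itemize}

\begin{lemma}\label{lem:router}
Suppose that the vectors passed to $\route$ have at most $14n$ nonzero entries in total. Then the router takes $n^{1+o(1)}\tau$ time in total and makes $n^{1+o(1)}$ explicit changes to $X$. Let $\bar c$ be the sum of the vectors so far. After each operation there exists a flow $\tilde x$, feasible for $\bar c$, with $\loss(\tilde x)\le n^2$ and with $X/2\le\tilde x\le3X/2$ on the non-terminal arcs.
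\end{lemma}

We prove this in Section~\ref{sec:router}. The flow $\tilde x$ is never computed. We use the router only to learn which arcs are useful: a non-terminal arc is \emph{heavy} if $X\ge n^3$ on it.

\subsection{Scaling with contraction}

The groups are the strongly connected components of an auxiliary graph, maintained by Theorem~\ref{thm:static}(b). Initially this graph has just the terminal arcs. We also keep a flow $x$ that is feasible for $b$ and uses only terminal and heavy arcs. Initially it has $b_v$ on $(v,z)$ if $b_v>0$, and $-b_v$ on $(a,v)$ if $b_v<0$. Phase $j=1,2,\dots$ has four steps.

\begin{enumerate}
\item \emph{Clean.} Set $x$ to zero on the terminal arcs from the group of $a$ to the group of $z$. While an ordinary group has positive flow both on an arc from $a$ and on an arc to $z$, subtract the smaller value from both. Let $M_j$ be the maximum of $|b(Y)|$ over the ordinary groups and of $x$ over the external non-terminal arcs. If $M_j=0$, stop. Otherwise let $\alpha_j=n^{15}/M_j$ and $\xi_j=n^{-9}M_j$.

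\item \emph{Route.} For each ordinary group $Y$, round $\alpha_jb(Y)$ towards zero to a multiple of $n^{-4}$. Call $Y$ \emph{active} if the result is nonzero, and in that case place the result on one vertex of $Y$. If some group is active, pass this vector to $\route$.

\item \emph{Augment.} Build a network on the groups of $a$ and $z$ and the groups incident to external heavy arcs. Each external heavy arc $e$ appears with infinite capacity, and its reverse with capacity $x_e$. Each ordinary group of the network gets an arc from the group of $z$, with capacity its total flow on arcs to $z$. It also gets an arc to the group of $a$, with capacity its total flow on arcs from $a$. Round the capacities down to multiples of $1/\alpha_j$, compute an acyclic maximum flow from the group of $z$ to the group of $a$, and augment $x$ by it. When withdrawing flow from the terminal arcs of a group, empty them one at a time. Call the result $x_j$.

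\item \emph{Contract.} An external arc is \emph{abundant} if $x_j\ge n^4\xi_j$ on it. Add to the auxiliary graph all new arcs with $X>0$ and the reverses of the abundant arcs. Pass the resulting merges to the router.
\end{enumerate}

\begin{lemma}\label{lem:phases}
All calls to the router are legal, $\loss(x_j)\le\xi_j$, and $M_{j+1}\le n^{-3}M_j$. A group is active in at most seven phases. An arc is both heavy and external in at most six phases.
\end{lemma}

\begin{proof}
We use induction over the first $n^3$ phases, and show at the end that there are no more.

An optimal flow scaled by $\alpha_j$ has loss zero, and the rounding in step~2 changes the balances by at most $n^{-3}$ in total. By (O1), the call to $\route$ is legal. Let $\bar\alpha_j=\alpha_1+\dots+\alpha_j$, which lies between $\alpha_j$ and $2\alpha_j$, and let $\bar c_j$ be the value of $\bar c$ after step~2. Summing the rounding errors gives
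\begin{equation}\label{eq:round}
\sum_{Y\text{ ordinary}}|\bar c_j(Y)-\bar\alpha_jb(Y)|\le1,
\end{equation}
both for the current partition and for all later ones.

Take $\tilde x$ from Lemma~\ref{lem:router} and make it feasible for $\bar\alpha_jb$ by (O1). Move the flow of each non-terminal arc $(u,v)$ that is not heavy to the arcs $(u,z)$ and $(a,v)$. Each unit moved adds one to the loss, and at most $\frac32n^5$ units are moved. Dividing by $\bar\alpha_j$ gives a flow $x'$ on the heavy and terminal arcs that is feasible for $b$ and has loss at most $2n^5/\alpha_j$.

The difference $x'-x$ is a residual flow of value $\loss(x)-\loss(x')$ from the group of $z$ to the group of $a$. Because of the cleaning, all its simple paths in this direction lie in the network of step~3. Rounding lowers the capacity of any cut by at most $n^2/\alpha_j$. Hence $\loss(x_j)\le(2n^5+n^2)/\alpha_j\le\xi_j$.

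It follows that no abundant arc enters $Z$. So no arc of the auxiliary graph leaves $Z$, and the merges are legal. Abundant arcs cease to be external. The remaining external arcs, at most $n^2$ of them, each carry less than $n^4\xi_j$. Thus $M_{j+1}\le n^6\xi_j=n^{-3}M_j$.

A group that is active in phase $j$ has $|b(Y)|\ge n^{-19}M_j>M_{j+7}$, so it has been merged before phase $j+7$. At most $2n$ groups ever exist, which gives the bound $14n$ required by the router.

Next, consider the flow $\tilde x$ of phase $j$ with the groups of phase $j+6$. By~\eqref{eq:round}, the sum of $|\bar c_j(Y)|$ over the ordinary groups is at most $1+2\alpha_jnM_{j+6}\le2$. The support of $\tilde x$ lies in the auxiliary graph, so it has no cycle of groups. By (O2), external arcs have $\tilde x\le n^2+2$. An arc that was heavy in phase $j$ has $\tilde x\ge n^3/2$, so it is no longer external.

Finally, a positive $M_j$ is attained by an active group or by an external heavy arc. There are therefore at most $14n+6n^2+1<n^3$ phases.
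\end{proof}

We keep the ordinary groups in a heap ordered by $|b(Y)|$, the external terminal arcs in a heap ordered by flow, and the external heavy arcs in a list. Each group stores its nonempty terminal arcs and their totals. Flows on terminal arcs never increase, so each is emptied at most once. The finite capacities in step~3 are at most $(n^2+1)M_j$, and so they are polynomially bounded in units of $1/\alpha_j$.

Apart from the router, the auxiliary graph, the merges and the emptied arcs, a phase thus costs $n^{o(1)}$ per active group and per external heavy arc. By Lemmas~\ref{lem:router} and~\ref{lem:phases}, the total is $n^{1+o(1)}\tau$.

\subsection{Recovering an exact flow}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We go through the phases backwards. For the groups of phase $j$ we construct a feasible flow $\hat x_j$ of loss zero that differs from $x_j$ by at most $n^3\xi_j$ on every external arc. In the phase where the algorithm stops, $x$ vanishes on all external arcs, and we take $x_j=\hat x_j=0$ and $\xi_j=0$.

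Cleaning and augmenting change an arc by at most the amount by which they reduce the loss. On the external arcs of phase $j+1$, the flow $\hat x_{j+1}$ is therefore within $\xi_j+n^3\xi_{j+1}\le2\xi_j$ of $x_j$. Extend it by using $x_j$ on the arcs that ceased to be external in phase $j$. The groups of phase $j$ now have imbalances of total absolute value at most $4n^2\xi_j$. These sum to zero within each ordinary group of phase $j+1$.

The parts of a group formed in phase $j$ are strongly connected in the auxiliary graph. Choose one part as the root, taking the part containing $a$ or $z$ if there is one. Send all surpluses to the root along an in-tree, and cover all deficits along an out-tree. Each arc changes by at most $4n^2\xi_j\le n^3\xi_j$. Only arcs abundant in phase $j$ lose flow, so the result $\hat x_j$ is nonnegative. No arc inside a group enters $Z$, so the loss stays zero.

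Each arc of the auxiliary graph is processed once, for the phase in which its ends were merged. If we order the vertices so that every group is an interval, a search tree gives each imbalance in $O(\log n)$ time. We return $\hat x_1$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add $a$, $z$ and the terminal arcs to $I(P,R)$; the neighbor structure extends in the obvious way. Set $b_p=s_p$ and $b_r=-d_r$, and apply Theorem~\ref{thm:flow}.

If a vertex $v\notin P$ sends flow to $z$, cancel the same amount on arcs entering $v$, and let their tails send it to $z$ instead. Here $v\in Z$, and so the tails lie in $Z$ as well. Symmetrically, move any flow on $(a,v)$ with $v\notin R$ forward to the ranges. The loss remains zero, and the non-terminal arcs now carry a matching. Every matching extends to a feasible flow that sends its unused supply into $z$, so ours is maximum.
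\end{proof}

The pruning procedure of~\cite{CCCK} reduces the matching to fewer than $n$ edges within the same time bound.

Disks lift to halfspaces in $\Reals^3$. There, both kinds of queries are answered by Chan's dynamic convex hulls~\cite{Chan}, one of them after dualizing, with $\tau=\polylog n$. For boxes, dynamic range trees give $\tau=\polylog n$. For halfspaces in $\Reals^d$, the structure of Agarwal and Matou\v sek~\cite{AM} gives $\tau=O(n^{1-2/(\lfloor d/2\rfloor+1)+\eps})$.

Given a cover by complete bipartite graphs, replace each of them by a vertex of balance zero, as in~\cite{CCCK}, and reduce all degrees to a constant by binary trees. This acyclic graph has $O(\sigma)$ vertices, and a dictionary is a neighbor structure for it. We apply Theorem~\ref{thm:flow} and move the terminal flows as above, in one backward and one forward pass. The flow through each complete bipartite graph is then split greedily into pairs.

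\section{The router}\label{sec:router}

\subsection{Frames and plans}

Let $h=\lceil30\log_2n\rceil$ and $\Delta=K\lceil\log n\rceil^4$. The first component finds well-connected sets in a growing undirected multigraph. It has an integer parameter $w\ge1$ and keeps the nodes partitioned into \emph{cores}. A new node is a core by itself, and cores change only by merging. The \emph{frame} of a core $B$ consists of $B$ and of every node $v$ such that $w$ edges between $v$ and $B$ have arrived since $B$ was formed. The frame ceases to exist when $B$ is merged. Two nodes are \emph{covered} if one lies in the frame of the other's core.

\begin{lemma}\label{lem:frames}
Suppose that at most $2n$ nodes and $n^2$ edges arrive, that each edge joins two nodes that are not covered at its arrival, and that no degree exceeds $\Delta w$. We can maintain the cores and frames, in amortized time $n^{o(1)}$ per arrival, so that the following hold.
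\begin{enumerate}
\item[(a)] At most $Kwn\log^2n$ edges arrive.
\item[(b)] A node belongs to at most $J+\Delta$ frames over time.
\item[(c)] For every node set $S$, with $\partial S$ the edges having exactly one end in $S$,
\[
\sum_F\min\{|F\cap S|,|F\setminus S|\}\le\Gamma\,|\partial S|/w .
\]
The sum is over all present and past frames, and $\Gamma=n^{o(1)}$ does not depend on $w$.
\end{enumerate}
\end{lemma}

The second component maintains a short way to transport a vector. Let $G$ be an undirected graph with polynomially bounded lengths that undergoes fewer than $n^2$ edge updates. Let $G^+$ be $G$ together with a \emph{return edge} $(z,a)$ of length $2^{-h}$. Let $c$ be a vector of sum zero whose support stays in one component, and let $\opt(c)$ be the minimum of $\sum_e\ell_e|f_e|$ over the signed flows $f$ in $G^+$ with $\dv f=c$.

A \emph{link} is an ordered pair of vertices with a fixed real \emph{rate} $\rho$ and a fixed length $d$. Either it is the return edge, with $d=2^{-h}$, or its ends are at distance at most $d$ in the current graph $G$. A \emph{plan} for $c$ is a set of links whose rates, viewed as a flow, have divergence $c$. Its \emph{cost} is $\sum|\rho|d$.

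\begin{lemma}\label{lem:plans}
After preprocessing in $n^{o(1)}$ time per vertex and edge, we can maintain a plan of cost at most $\Gamma\opt(c)$, where $\Gamma=n^{o(1)}$. The time and the number of links created are at most $\Gamma$ per edge update, amortized. The vector $c$ can be replaced at amortized cost $\Gamma$ per nonzero entry of the new vector.
\end{lemma}

Fix a power of two $\Gamma=n^{o(1)}$ that works in both lemmas and is at least $\gamma$ and $100h\Delta$. Set
\[
\delta=\Gamma^{-3},\qquad w=16\Gamma^4,\qquad q=\Gamma^{-10},\qquad\eta=q/4 .
\]

\subsection{The network}

Each vertex of $D$ has a \emph{current copy}, which is occasionally replaced by a new one. We identify a vertex with its current copy. For each \emph{level} $i=1,\dots,h$ we run an instance of Lemma~\ref{lem:frames} whose nodes are all the copies, current or old. Level $0$ has a single frame containing all copies.

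The \emph{network} is an undirected graph on the vertices of $D$ and one \emph{hub} for each frame. It has four kinds of edges.
\begin{itemize}
\item When a current copy of $v$ joins a frame $F$ of level $i$, we add a \emph{spoke} $vF$ of length $2^{-i}$, oriented from $v$ to the hub.
\item Each call to $\merge$ adds a \emph{tie} of length $2^{-h}$ between the two groups.
\item The return edge $(z,a)$ has length $2^{-h}$.
\item During $\route(c)$ we set $c_a=-\sum_{v\ne a}c_v$ and maintain a plan for $c$, where $G$ consists of the spokes and ties. Each link other than the return edge is given a \emph{bypass}, an edge with the same ends and length $\Gamma^4d$.
\end{itemize}
The network carries a signed flow $f$, which is zero on new edges. Spokes and bypasses can be \emph{retired}. A retired edge leaves the network but keeps its flow forever. We retire a spoke when its frame ceases to exist, and a bypass when its link leaves the plan or the call ends.

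During $\route(c)$, a clock runs from $0$ to $1$ and $\bar c$ grows at rate $c$. Counting retired edges, we maintain the invariant
\begin{equation}\label{eq:inv}
\dv X+\dv f=\bar c ,
\end{equation}
where $\bar c$ is zero at the hubs.

The \emph{load} of a spoke or bypass is $\ld_e=\ell_ef_e$. We store an approximation $\sld_e$, a multiple of $\eta/4$ with $|\sld_e-\ld_e|\le\eta$, and give the edge the gradient $g_e=\ell_e\sld_e$. Ties have gradient $0$, and the return edge has gradient $1/\Gamma$. The network is stored in the structure of Theorem~\ref{thm:cycle}.

An arc $(u,v)$ of $D$ is \emph{flagged} in a frame $F$ of level $i<h$ if $u,v\in F$, the two vertices are not covered on level $i+1$, and
\[
\sld_{vF}-\sld_{uF}<\delta .
\]

A new bypass must \emph{reserve} a route in $G$. For this we keep $G$ in a second instance of Theorem~\ref{thm:cycle}, with zero gradients. For a link $(u,v)$ of length $d$, temporarily insert an edge $(v,u)$ of length $d$ and gradient $-1$. Some cycle has ratio at most $-1/(2d)$. So we get a walk $W$ with $g(W)=-k<0$ and $\ell(W)\le2\gamma dk$. Sending $1/k$ along $W$ and ignoring the temporary edge defines a unit flow from $u$ to $v$ in $G$, the reserved route.

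We record the traffic of $2/(\Gamma^4d)$ times this flow, which is at most $4\Gamma^{-3}$ in total. A spoke is \emph{exhausted} once the second instance reports it, with threshold $1$.

\subsection{The steps}

To execute $\route(c)$, we repeatedly perform the first applicable step below, until the clock reaches~$1$. Every change to $G$ is passed on to the plan.

\begin{enumerate}
\item \emph{Retire.} If a bypass has $|\sld|\ge1$, retire it. If a spoke of $v$ has $|\sld|\ge1$ or is exhausted, or if $v$ has degree $\Delta w$ on some level, \emph{reset} $v$. That is, give $v$ a new copy with a new spoke on level $0$, and then retire the spokes of the old copy.
\item \emph{Install.} If a link needs a bypass, reserve a route and create the bypass.
\item \emph{Push.} If an arc $(u,v)$ is flagged in a frame $F$ of level $i$, add $\delta2^i$ to $X_{uv}$ and to $f_{vF}$, and subtract it from $f_{uF}$. Insert an edge $uv$ on level $i+1$.
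\item \emph{Circulate.} If the walk $W$ maintained for the network has ratio at most $-q$, add $q/(2\ell(W))$ units along $W$ to $f$.
\item \emph{Advance.} Let the clock run. Each link changes the flow on its bypass, or on the return edge, at its rate. Stop when the clock reaches $1$, or when this drift has changed the load of some bypass by $\eta/4$ since its $\sld$ was last refreshed.
\end{enumerate}

We refresh $\sld_e$ after a push involving $e$, when $e$ stops the clock, and when $e$ is reported in step~4, with threshold $\eta/4$. This keeps $|\sld_e-\ld_e|\le\eta$. The drift in step~5 is implicit, and the next stopping time comes from a heap.

All steps preserve~\eqref{eq:inv}. Since step~1 has priority, loads stay in $[-2,2]$, the reserved traffic of a spoke stays at most $2$, and the degree condition of Lemma~\ref{lem:frames} holds.

\subsection{Analysis}

We analyze the execution as long as there have been at most $n$ resets, so that there are at most $2n$ copies, and no structure has reached $n^2$ updates. We will see that neither limit is attained. The first lemma says that $X$ can absorb almost all of the flow in the network.

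\begin{lemma}\label{lem:absorb}
At any time there is a flow $x'$ on $D$ with $X/2\le x'\le3X/2$ such that $x'$, together with the flow on the return edge, has divergence $\bar c$ on the groups, up to a total error of $8n$.
\end{lemma}

\begin{proof}
Start from~\eqref{eq:inv}. A bypass, retired or not, carries at most $2/(\Gamma^4d)$. Move this flow to its reserved route. Every spoke now has load at most $4$ in absolute value. Ties lie inside groups and can be ignored. Deleting the spokes of level $0$ causes an error of at most $4\cdot2n$.

The spokes of a level $i\ge1$ define a divergence on the copies. The flows on the spokes of one frame sum to zero. By Lemma~\ref{lem:frames}(c), the divergence of any set $S$ of copies has absolute value at most
\[
4\cdot2^i\,\Gamma|\partial S|/w=\tfrac12\,\delta2^{i-1}|\partial S| .
\]
By the max-flow min-cut theorem, the same divergence is produced by a signed flow of at most $\frac12\delta2^{i-1}$ on each edge of level $i$. Each such edge stands for a push of $\delta2^{i-1}$ on an arc. Adding these signed flows to $X$ gives $x'$.
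\end{proof}

For a link $e$, write $\ell_e$ and $g_e$ for the length and gradient of the edge that carries it, and let $\nu=\sum_{\text{links}}|\rho_e|\ell_e$. The loads drift at total speed at most $\nu$. The next lemma will let us charge this drift to a drop in energy.

\begin{lemma}\label{lem:drift}
If none of steps 1--4 applies, then
\begin{equation}\label{eq:drift}
\sum_{\text{links}}\rho_eg_e\le c(Z)/\Gamma-2\eta\nu+n^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=\Gamma^{-9}\ge\gamma q$. No cycle has ratio below $-\kappa$. Thus the weights $\kappa\ell_e\pm g_e$ on the two directions of the edges admit no negative cycle, and there are potentials $y$ with
\[
|y_u-y_v-g_e|\le\kappa\ell_e\qquad\text{for every edge $e=(u,v)$ of the network.}
\]
Since the plan has divergence $c$, we get $\sum\rho_eg_e\le\langle c,y\rangle+\kappa\nu$.

Let $x$ be feasible for $c$ with loss at most $n^{-3}$. We may assume that it uses only external arcs and has no cycle of groups. Put $c(Z)+\loss(x)$ units on the return edge, and use the ties to make the divergence exactly $c$. By (O2), the absolute values of all these flows sum to at most $n^{20}$. Recall that $2^{-h}\le n^{-30}$.

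For an arc $e=(u,v)$, let $i(e)$ be the highest level on which $u$ and $v$ share a frame. If $i(e)<h$, they are not covered on the next level. As $e$ is not flagged, its two spokes give
\[
y_v-y_u\ge(\delta-2\kappa)2^{-i(e)} .
\]
If $i(e)=h$, then $|y_v-y_u|=O(2^{-h})$. Ties satisfy the same bound, and $y_z-y_a=1/\Gamma+O(2^{-h})$. With $L=\sum_ex_e2^{-i(e)}$, we obtain
\[
\langle c,y\rangle\le(c(Z)+n^{-3})/\Gamma-(\delta-2\kappa)L+O(n^{-10}).
\]
Replacing each arc by its two spokes shows that $\opt(c)\le2L+O(n^{-10})$. By Lemma~\ref{lem:plans}, $\nu\le\Gamma^5\opt(c)$, and hence
\[
(\kappa+2\eta)\nu\le4\Gamma^{-4}L+O(n^{-10}).
\]
Since $4\Gamma^{-4}\le\delta-2\kappa$, these inequalities add up to~\eqref{eq:drift}.
\end{proof}

\begin{lemma}\label{lem:count}
There are $o(n)$ resets, and $n^{1+o(1)}$ steps and refreshes. The flow $x'$ of Lemma~\ref{lem:absorb} has loss at most $57n$.
\end{lemma}

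\begin{proof}
Define the \emph{energy}
\[
E=\frac12\sum_e\ld_e^2+\frac{f_{za}-\bar c(Z)}{\Gamma},
\]
where the sum is over the spokes and bypasses that are not retired, and $f_{za}$ is the flow on the return edge. Initially $E=0$. No arc leaves $Z$, so summing Lemma~\ref{lem:absorb} over the groups in $Z$ gives
\begin{equation}\label{eq:lower}
E\ge(\loss(x')-8n)/\Gamma\ge-8n/\Gamma .
\end{equation}
The energy changes as follows.
\begin{itemize}
\item Adding an edge does not change it, and retiring one does not increase it. Retiring an edge with $|\sld|\ge1$ lowers it by at least $1/4$.
\item A push changes it by $\delta(\ld_{vF}-\ld_{uF})+\delta^2\le3\delta^2$.
\item A circulation changes the loads by at most $q/2$ in total, so it changes the energy by at most $-q^2/2+\eta q/2+q^2/8=-q^2/4$.
\item While the clock runs, the energy changes at a rate of at most $\sum\rho_eg_e+\eta\nu-c(Z)/\Gamma$. By~\eqref{eq:drift}, this is at most $-\eta\nu+n^{-2}$.
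\end{itemize}
By Lemma~\ref{lem:frames}(a), there are at most $hKwn\log^2n\le\Gamma wn$ pushes. Together they add at most $3\delta^2\Gamma wn=48n/\Gamma$. The terms $n^{-2}$ add at most $n/\Gamma$ over all calls. By~\eqref{eq:lower}, we have $\loss(x')\le57n$, and all the decreases listed above sum to at most $57n/\Gamma$.

Therefore only $O(n/\Gamma)$ edges are retired with $|\sld|\ge1$. The number of circulations and the integral of $\nu$ over all clock time are both $n^{1+o(1)}$. This bounds the number of refreshes, and with it the number of advances.

By Lemma~\ref{lem:frames}(b), at most $2n(1+h(J+\Delta))$ spokes are created. The updates to $G$ and the nonzero entries of all vectors $c$ thus number at most $\Gamma n$, and at most $\Gamma^2n$ links are created. Each bypass serves a new link or replaces an overloaded bypass, so there are at most $2\Gamma^2n$ bypasses. Their reserved traffic is at most $8n/\Gamma$, which exhausts at most $16n/\Gamma$ spokes.

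Finally, at most $2hKwn\log^2n/(\Delta w)=O(n/\log n)$ copies reach degree $\Delta w$. So each of the three causes accounts for $o(n)$ resets.
\end{proof}

\subsection{Finding flagged arcs}

\begin{proof}[Proof of Lemma~\ref{lem:router}]
Lemmas~\ref{lem:absorb} and~\ref{lem:count}, together with (O1), give a flow $\tilde x$ of loss at most $65n\le n^2$. Lemma~\ref{lem:count} also bounds all the work except the search for flagged arcs. This search is our only access to $D$.

Number the cores of each level, and their frames, by integers below $4n$. Fix a level $i<h$. On level $i+1$, let $\id(v)$ be the number of the core of $v$, and let $\Phi(v)$ be the set of numbers of the present frames containing $v$. Then $u$ and $v$ are not covered exactly when $\id(u)\notin\Phi(v)$ and $\id(v)\notin\Phi(u)$. This says that $O(\Delta)$ integers of magnitude below $4n$ are nonzero. In that case one of the first $O(\Delta\log n)$ primes divides none of them.

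Take a frame $F$ of level $i$, one of these primes $\pi$, two residues $r,r'$ modulo $\pi$, and two possible stored loads $\beta,\beta'$ with $\beta'-\beta<\delta$. For each such choice we keep two sets of current copies:
\begin{align*}
U&=\{u\in F:\ \sld_{uF}=\beta,\ \ \id(u)\bmod\pi=r,\ \ r'\notin\Phi(u)\bmod\pi\},\\
U'&=\{v\in F:\ \sld_{vF}=\beta',\ \ \id(v)\bmod\pi=r',\ \ r\notin\Phi(v)\bmod\pi\}.
\end{align*}
An arc is flagged exactly when it leads from $U$ to $U'$ for some choice. A vertex lies in $n^{o(1)}$ of these sets, and its memberships change only when one of its spokes is added, retired or refreshed. The sets thus undergo $n^{1+o(1)}$ updates in total. We store each of them in a neighbor structure, created at its first use.

An inserted vertex is \emph{pending} in its set until a query shows that it has no neighbor in the partner set, in the relevant direction. For every flagged arc, the end that was inserted later is pending. So it suffices to query pending vertices. Each query either leads to a push or ends a pending status, and hence there are $n^{1+o(1)}$ queries.
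\end{proof}

\section{Maintaining the frames}\label{sec:frames}

We now prove Lemma~\ref{lem:frames}. A singleton core has \emph{rank} $0$. We merge only $K$ or more cores of the same rank $j$, and the result has rank $j+1$. Since $K^J>2n$, all ranks are below $J$. Fewer than $4n$ cores are ever formed. A node lies in at most $J$ cores, and each further frame that it joins uses $w$ of its edges. This proves~(b).

An edge $uv$ that arrives while its ends lie in cores $B_u$ and $B_v$ creates two \emph{half-edges}, $(u,B_v)$ and $(v,B_u)$. A half-edge $(u,B)$ is \emph{alive} until $B$ is merged. Covered pairs receive no edges, so at most $w$ half-edges have the same node and the same core.

\paragraph{The algorithm.}
After the $t$-th edge has arrived, let $2^s$ be the largest power of two dividing $t$. For each rank $j$, take the half-edges of the last $2^s$ edges that are alive and whose core has rank $j$. They form a bipartite multigraph between nodes and cores. Give a node weight $1$ and a core $B$ weight $|B|$. Repeat the following until the multigraph is empty.
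\begin{enumerate}
\item While some vertex has degree less than $2Kw$ times its weight, delete it and \emph{charge} its remaining half-edges to it.
\item Partition the rest by Theorem~\ref{thm:static}(c). In each piece with at least $K$ cores, merge these cores and delete them from the multigraph.
\end{enumerate}
In the second step, at least half of the half-edges belong to nodes that keep at least half of their degree inside their piece. Such a node is adjacent to at least $K$ cores of its piece. So each round removes at least a quarter of the half-edges. An edge takes part in this procedure for $O(\log n)$ values of $t$, and the time bound follows.

\paragraph{Counting the edges.}
Let $t(B)$ be the last time after whose processing $B$ is still a core. Fewer than $4n$ edges have one of their two cores merged at the very time of their arrival. Consider any other edge $uv$, arriving at time $t_0$, and name its ends so that $t_0\le t(B_u)\le t(B_v)$.

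Let $t$ be the integer in $[t_0,t(B_v)]$ that is divisible by the largest power of two, say $2^s$. The numbers $t\pm2^s$ are divisible by $2^{s+1}$, so they lie outside this interval. Hence the half-edge $(u,B_v)$ is considered at time $t$. It is still alive afterwards, so it has been charged to $u$ or to $B_v$.

Moreover, $t$ is an odd multiple of $2^s$ at distance less than $2^s$ from both $t(B_u)$ and $t(B_v)$. Each of the two cores therefore determines $t$ up to $O(\log n)$ choices. So a core $B$ receives $O(Kw|B|\log n)$ of the charges just selected, and the sizes of all cores sum to at most $2nJ$. A node $u$ receives $O(KwJ^2\log n)$ of them, as there are at most $J$ choices for $B_u$ and $J$ for the rank of $B_v$. In total there are $O(KwnJ^2\log n)$ edges, which proves~(a).

\paragraph{The cut condition.}
Fix $S$ and write $m(A)=\min\{|A\cap S|,|A\setminus S|\}$. Color each node by its side of $S$, and each core by the side of the majority of its members, breaking ties arbitrarily. Suppose that a half-edge $(u,B)$, coming from the edge $uv$, has ends of different colors. Then $uv\in\partial S$, or $v$ is in the minority of $B$. For a fixed $B$, the second case accounts for at most $\Delta w\,m(B)$ half-edges.

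Let $B'$ be formed from the cores $B$ of one piece, and let $\mathcal U$ be the color class of smaller volume in this piece. Every core had degree at least $2Kw|B|$. If $k$ half-edges of the piece have ends of different colors, then
\[
m(B')\le\sum_Bm(B)+\sum_{B\in\mathcal U}|B|\le\sum_Bm(B)+\frac{\gamma k}{2Kw}.
\]
Let $m_j$ be the sum of $m(B)$ over all cores that ever had rank $j$. Each core is merged at most once, so
\[
m_{j+1}\le m_j+\frac{\gamma}{2Kw}\bigl(2|\partial S|+\Delta w\,m_j\bigr)\le\gamma^2\bigl(m_j+|\partial S|/w\bigr),
\]
where we used $\Delta/K=\polylog n$. As $m_0=0$, we get $\sum_jm_j\le\gamma^{O(J)}|\partial S|/w$.

For the frame $F$ of $B$, the value $m(F)$ is at most $m(B)$ plus the number of nodes of $F\setminus B$ whose color differs from that of $B$. Each of these nodes has $w$ half-edges to $B$. Hence
\[
\sum_Fm(F)\le(1+\Delta)\sum_jm_j+2|\partial S|/w\le K\gamma^{O(J)}|\partial S|/w,
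\]
which proves~(c). \qed

\section{Maintaining a plan}\label{sec:plans}

We start with a static routing. It is the oblivious routing of Rozho\v n et al.~\cite{RGHZL}, with its paths cut so that any one vertex or edge affects few pieces.

\begin{lemma}\label{lem:oblivious}
Let $H$ be an undirected graph with polynomially bounded lengths. In $n^{o(1)}$ time per vertex and edge we can compute a family of paths, called \emph{segments}, and for each vertex $v$ a vector $\mathcal R(v)$ of rates on the segments, with the following properties.
\begin{enumerate}
\item[(a)] $\mathcal R(v)$ is a unit flow from $v$ to a fixed root of its component.
\item[(b)] $\mathcal R(v)$ has $\polylog n$ nonzero entries, and each edge lies on $\polylog n$ segments.
\item[(c)] For each edge $e=uv$, the cost of $\mathcal R(u)-\mathcal R(v)$ is at most $\ell_e\polylog n$.
\end{enumerate}
\end{lemma}

\begin{proof}
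Treat each component separately. Apply Theorem~\ref{thm:static}(d) to $O(\log n)$ consecutive radii $2^i$. At the smallest radius use the singletons, and at the largest use one shortest-path tree. For a tree $C$ of radius $2^i$, take the minimum of $2^i$ and the distance from $v$ to the vertices outside $C$. These values are $1$-Lipschitz in $v$. For each $v$ they sum to at least $2^i$, and only $\polylog n$ of them are nonzero. Normalize them to a probability vector $p_i(v)$. For an edge $e=uv$ we then have
\[
\|p_i(u)-p_i(v)\|_1\le2^{-i}\ell_e\polylog n .
\]
For intersecting trees $C$ and $C'$ of radii $2^i$ and $2^{i+1}$, fix a common vertex. Join the root of $C$ to the root of $C'$ by the two tree paths to this vertex, a walk of length $2^i\polylog n$. Let $\mathcal R(v)$ send $p_i(v)_C\cdot p_{i+1}(v)_{C'}$ along it. The divergences telescope, which gives~(a). Two product distributions differ in $\ell_1$ by at most the sum of the differences of their factors, which gives~(c).

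Finally, decompose each tree into heavy paths, and let the segments be the dyadic intervals of these paths. A path to the root consists of $O(\log^2n)$ segments, and an edge lies on $O(\log n)$ segments per tree. This gives~(b).
\end{proof}

We extend $\mathcal R$ linearly to vectors on the vertices.

\begin{proof}[Proof of Lemma~\ref{lem:plans}]
We divide the plan into \emph{tiers} $0,\dots,J$, which are rebuilt periodically in the manner of Bentley and Saxe~\cite{BS}. Tier $j$ has its own instance of Theorem~\ref{thm:sparsifier} for $G$, with vertex set $T_j$ and graph $H_j$.

To \emph{build} tier $j$, discard the links of the tiers up to $j$. Let $c_j$ be $c$ minus the divergence of the remaining links. Set $T_j$ to the support of $c_j$ together with $a$ and $z$, and take a snapshot of $H_j$ plus the return edge. Apply Lemma~\ref{lem:oblivious} to the snapshot, splitting segments so that the return edge is a segment by itself. The nonzero entries of $\mathcal R(c_j)$ become the links of tier $j$. The vector $c_j$ can be transported in $G^+$, and hence in the snapshot, so these links have divergence $c_j$.

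For a new vector $c$ we build tier $J$. After the $t$-th subsequent update of $G$, we treat the tiers from the top down. For tier $j$, update $H_j$, and add to $T_j$ the ends of all links just dropped from higher tiers. \emph{Mark} these ends, and also the ends of all edges inserted into $H_j$. Then \emph{drop} each link of tier $j$ whose segment has lost an edge, or has a nonzero entry in $\mathcal R(v)$ for a marked vertex $v$ of the snapshot. When all tiers are done, build tier $j$ for the largest $j$ such that $K^j$ divides $t$. As $t<K^J$, we have $j<J$.

The last step restores the divergence to $c$. The segment of every remaining link, other than the return edge, is still a path in $H_j$. So its length is at least the distance of its ends in $G$, and we have a plan.

An update drops at most $\gamma\polylog n$ links of a tier directly, and as many again for each link dropped above it. That is $\gamma^{O(J)}$ links in total. When a tier $j<J$ is built, $c_j$ is the divergence of the links dropped from higher tiers since one of those tiers was last built. This was at most $K^{j+1}$ updates ago. The build therefore costs $K^jn^{o(1)}$, and it happens at most once in $K^j$ updates. Building tier $J$ costs $n^{o(1)}$ per nonzero entry of $c$.

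It remains to bound the current cost $C_j$ of a nonempty tier $j$. Let $c'$ be $c$ minus the divergence of the current links of the higher tiers. Then $\opt(c')\le\opt(c)+\sum_{i>j}C_i$. The support of $c'$ lies in $T_j$, as do $a$ and $z$. So the current graph $H_j$, with the return edge, carries a flow of divergence $c'$ and cost at most $\gamma\opt(c')$.

Let $f$ be the restriction of this flow to the edges that survive from the snapshot. At every unmarked vertex of the snapshot, $\dv f=c'=c_j$. Hence $\mathcal R(\dv f)$ and $\mathcal R(c_j)$ agree on every link that has not been dropped. By Lemma~\ref{lem:oblivious}(c),
\[
C_j\le\gamma^2\Bigl(\opt(c)+\sum_{i>j}C_i\Bigr).
\]
It follows that $\sum_jC_j\le\gamma^{O(J)}\opt(c)$.
\end{proof}

\section{Bottleneck distances}\label{sec:bottleneck}

The binary search in~\cite{CCCK} relies on distance selection, for which the known algorithms take about $n^{4/3}$ time. We avoid the search by running our algorithm at the optimal distance without knowing that distance.

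\begin{proof}[Proof of Theorem~\ref{thm:bottleneck}]
By exchanging $P$ and $Q$ if necessary, assume that the total supply is at most the total demand. Let $\lambda^*$ be the optimal distance. Let the non-terminal arcs of $D$ be the pairs in $P\times Q$ at distance at most $\lambda^*$. Some feasible flow sends nothing into $z$, so we may take $Z=\{z\}$. Then $c(Z)=0$ in every call, and the router can test inequality~\eqref{eq:drift} by maintaining its two sums.

Only the search for flagged arcs depends on $\lambda^*$. Call a pair in $P\times Q$ a \emph{candidate} if it would be flagged were it an arc. For each pair of sets $U,U'$ from the proof of Lemma~\ref{lem:router}, we maintain a closest pair between $U\cap P$ and $U'\cap Q$. By Eppstein's reduction~\cite{Eppstein}, an update takes amortized time $O(\tau\log^2n)$. A heap then gives the shortest candidate. Flagged terminal arcs are found as before.

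We now restrict step~3 to terminal arcs and replace step~5 by the following rule: advance if~\eqref{eq:drift} holds, and otherwise push on the shortest candidate. In the second case, Lemma~\ref{lem:drift} shows that some arc of $D$ is flagged. That arc is not terminal, so it is a candidate of length at most $\lambda^*$. Thus the shortest candidate is an arc of $D$.

Every push is therefore on a flagged arc of $D$, and~\eqref{eq:drift} holds during every advance. The analysis of the router applies unchanged. The algorithm returns a maximum matching of $D$, which is satisfying and has no edge longer than $\lambda^*$.
\end{proof}

For the Euclidean plane we have $\tau=\polylog n$~\cite{Chan}. For $\Reals^d$ with $d\ge3$, the structure of~\cite{AM} gives a total time of $O(n^{2-2/(\lceil d/2\rceil+1)+\eps})$.

\section{Conclusions}

Up to a subpolynomial factor, a maximum matching with real supplies and demands costs no more than $n$ dynamic emptiness operations. Conversely, a maximum matching tells us whether any point lies in any range, so it is at least as hard as detecting an incidence offline. Any remaining gap is thus a gap between offline and dynamic range searching.

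We do not obtain $O(n\polylog n)$ time for disks, and our subpolynomial factor is far too large for practice. Wice~\cite{Wice} achieves polylogarithmic overhead on explicit graphs with integer data. Can the same be done with implicit arcs and real balances? It would also be interesting to minimize the total Euclidean length of the matching, exactly and on the real RAM. Our proof does not extend to this problem, because Lemma~\ref{lem:absorb} changes the flow on the arcs without regard to their costs.

\begin{thebibliography}{99}\small
\bibitem{AM} P.~K. Agarwal and J.~Matou\v sek. Dynamic half-space range reporting and its applications. \emph{Algorithmica} 13, 1995.
\bibitem{ABCP} B.~Awerbuch, B.~Berger, L.~Cowen and D.~Peleg. Near-linear time construction of sparse neighborhood covers. \emph{SIAM J. Comput.} 28, 1998.
\bibitem{BS} J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I: static-to-dynamic transformation. \emph{J. Algorithms} 1, 1980.
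\bibitem{BCK} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva and A.~Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. \emph{FOCS} 2023.
\bibitem{CCCK} S.~Cabello, S.-W. Cheng, O.~Cheong and C.~Knauer. Geometric matching and bottleneck problems. arXiv:2310.02637, 2023.
\bibitem{Chan} T.~M. Chan. Dynamic geometric data structures via shallow cuttings. \emph{Discrete Comput. Geom.} 64, 2020.
\bibitem{CKLMP} L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans and M.~Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. \emph{STOC} 2024. Full version: arXiv:2311.18295.
\bibitem{CKLPPS} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS} 2022.
\bibitem{CKMST} P.~Christiano, J.~A. Kelner, A.~M\k{a}dry, D.~A. Spielman and S.-H. Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. \emph{STOC} 2011.
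\bibitem{CGLNPS} J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng and T.~Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. \emph{FOCS} 2020.
\bibitem{DOSV} D.~Dadush, J.~B. Orlin, A.~Sidford and L.~A. V\'egh. From incremental transitive cover to strongly polynomial maximum flow. arXiv:2510.20368, 2025.
\bibitem{EIK} A.~Efrat, A.~Itai and M.~J. Katz. Geometry helps in bottleneck matching and related problems. \emph{Algorithmica} 31, 2001.
\bibitem{Eppstein} D.~Eppstein. Dynamic Euclidean minimum spanning trees and extrema of binary functions. \emph{Discrete Comput. Geom.} 13, 1995.
\bibitem{KMP} R.~Kyng, S.~Meierhans and M.~Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. \emph{STOC} 2024.
\bibitem{LS} J.~Li and T.~Saranurak. Deterministic weighted expander decomposition in almost-linear time. arXiv:2106.01567, 2021.
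\bibitem{Orlin93} J.~B. Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.} 41, 1993.
\bibitem{Orlin13} J.~B. Orlin. Max flows in $O(nm)$ time, or better. \emph{STOC} 2013.
\bibitem{RGHZL} V.~Rozho\v n, C.~Grunau, B.~Haeupler, G.~Zuzic and J.~Li. Undirected $(1+\eps)$-shortest paths via minor-aggregates: near-optimal deterministic parallel and distributed algorithms. \emph{STOC} 2022.
\bibitem{ST} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.} 26, 1983.
\bibitem{Wice} A.~Wice. Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496, 2026.
\end{thebibliography}

\end{document}
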